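\documentclass[12pt]{amsart}
\usepackage{amssymb, amsthm, amsmath}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{remark}[equation]{Remark}

\newcommand{\z}{\mathbb Z}
\newcommand{\n}{\mathbb N}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\en}{\operatorname{end}}
\newcommand{\cH}{\mathcal H}

\begin{document}

\title[Amenability and cubic complexity]{Cubic complexity is the threshold for amenability of automorphism groups of subshifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a subshift $X$ with word complexity $c_X(n)=o(n^3/\log^2 n)$ has an amenable automorphism group, gaining a factor of $n$ over a theorem of Cyr and Kra. The exponent $3$ is optimal: for every $\varepsilon>0$ we construct a transitive subshift with $c_X(n)=O(n^{3+\varepsilon})$ whose automorphism group is not amenable. In particular, zero entropy does not force amenability. The examples come from a contracting self-similar group, which we prove is not amenable.
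\end{abstract}

\maketitle

\section{introduction}

A subshift is a closed set $X$ of bi-infinite sequences over a finite alphabet that is invariant under the shift $\sigma$. Its complexity function $c_X(n)$ counts the words of length $n$ occurring in $X$. (Definitions are collected in Section~\ref{prelim}.)

Slow growth of $c_X(n)$ limits the structure that $X$ can carry. Dykstra, Ormes and Pavlov \cite{DOP}, building on \cite{OP}, found the growth rates that a transitive subshift needs in order to contain a given number of minimal subsystems. In this paper we look for a threshold of the same kind for the group $\Aut(X)$ of symmetries of $X$: how fast must $c_X(n)$ grow for $\Aut(X)$ to be nonamenable? The answer is again governed by the number of subsystems that $X$ has room for.

The automorphism group of a nontrivial full shift contains a nonabelian free group \cite{BLR}. At the other extreme, linear or nearly linear complexity places severe restrictions on $\Aut(X)$ \cite{CK1, DDMP, PS}. Cyr and Kra proved that $\Aut(X)$ is amenable if
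\begin{equation}\label{CKbound}
c_X(n)=o(n^2/\log^2 n)
\end{equation}
\cite{CK3}, and also if $X$ is minimal and $\log c_X(n)=o(n^\beta)$ for some $\beta<1/2$ \cite{CK2}. Frisch, Seward and Zucker \cite{FSZ} pointed out that no zero entropy subshift with a nonamenable automorphism group was known. So for general subshifts the threshold could have been anywhere between quadratic and exponential growth.

We show that it is cubic. In Section~\ref{upper} we improve (\ref{CKbound}) as follows.

\begin{theorem}\label{thmupper}
If $X$ is a subshift with $c_X(n)=o(n^3/\log^2 n)$, then $\Aut(X)$ is amenable.
\end{theorem}

In Section~\ref{sharp} we show that the exponent cannot be increased, even for the class of transitive subshifts with a recurrent transitive point studied in \cite{DOP}.

\begin{theorem}\label{thmlower}
For every $\varepsilon>0$ there is a subshift $X$, the orbit closure of a recurrent point, such that $c_X(n)=O(n^{3+\varepsilon})$ and $\Aut(X)$ is not amenable.
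\end{theorem}

We do not determine what happens in the window between $n^3/\log^2 n$ and $n^{3+o(1)}$.

By \cite{CK2}, the subshifts in Theorem~\ref{thmlower} cannot be minimal. Ours contain uncountably many minimal subsystems, about $n^{1+\varepsilon}$ of which can be told apart by words of length $n$. The automorphisms move a marker along a background taken from any one of these. Over a single background they generate an amenable group, and nonamenability appears only when all backgrounds are used at once. This is the content of the next theorem, proved in Section~\ref{group}.

\begin{theorem}\label{thmgroup}
Let $m\geq 7$ be odd and let $K>m$. The group $G=G(m,K)$ defined in Section~\ref{defG} is a finitely generated contracting self-similar group, and it is not amenable.
\end{theorem}

Whether all contracting groups are amenable is a well-known question. They have no nonabelian free subgroups \cite{N2}, and they are amenable when generated by bounded automata \cite{BKN} or when the limit space has conformal dimension less than $2$ \cite{MNZ}. We know of no earlier nonamenable example.

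The same construction gives the threshold for topological full groups. Juschenko and Monod \cite{JM} proved that the topological full group of a minimal subshift is amenable. Matte Bon \cite{MB} proved amenability for all subshifts without isolated periodic points that satisfy (\ref{CKbound}). His exponent is optimal.

\begin{corollary}\label{corfull}
For every $\varepsilon>0$ there is a transitive subshift $Y$ without isolated points such that $c_Y(n)=O(n^{2+\varepsilon})$ and the topological full group of $Y$ is not amenable.
\end{corollary}

Several ingredients come from earlier work. The proof of Theorem~\ref{thmupper} combines a count of block maps in the spirit of \cite{CK3} with a diffusive estimate in the spirit of \cite{MB}. That estimate is a Carne--Varopoulos bound, which we obtain from the forward and backward martingales of Lyons and Zheng \cite{LZ}. The group $G$ is a fragmentation of a dihedral group in the sense of Nekrashevych \cite{N3}, taken simultaneously over all choices of parameters, as in the universal Grigorchuk group \cite{BGN}. Lemma~\ref{branch} uses a standard commutator argument from the theory of branch groups. The splitting of cocycles in Proposition~\ref{cocycle} follows Shalom's treatment of product groups \cite{Sh}. The main new step is to use this splitting to compare $G$ with its own small copies, which turns an almost invariant function into a better one with smaller support.

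\section{preliminaries}\label{prelim}

\subsection{Subshifts}

We refer to \cite{LM} for background. Let $\mathcal A$ be a finite set and let $\sigma(x)_i=x_{i+1}$ on $\mathcal A^\z$. A {\em subshift} is a nonempty closed set $X\subseteq \mathcal A^\z$ with $\sigma X=X$. We write $\mathcal L_n(X)$ for the set of words of length $n$ that occur in points of $X$, and $c_X(n)=|\mathcal L_n(X)|$. A word is {\em right-special} ({\em left-special}) if it can be extended in $X$ by two different letters on the right (left). A subshift is {\em transitive} if some orbit is dense and {\em minimal} if every orbit is dense. A point is {\em recurrent} if each of its words occurs in it at least twice.

The group $\Aut(X)$ consists of the homeomorphisms of $X$ that commute with $\sigma$. Each $g\in\Aut(X)$ has {\em range at most $r$} for some $r$, meaning that $(gx)_0$ is determined by $x_{-r}\cdots x_r$. Such a $g$ sends words of length $n+2r$ to words of length $n$. The {\em topological full group} of $X$ consists of the homeomorphisms $x\mapsto \sigma^{k(x)}x$ with $k:X\to\z$ continuous.

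\subsection{Amenability and cocycles}

A group is amenable if and only if all of its finitely generated subgroups are. Let $\Gamma$ be generated by a finite symmetric set $S$. We use two classical facts.

\begin{itemize}
\item (Kesten \cite{Ke}.) Let $w_t$ be a product of $t$ independent uniform elements of $S$. If $\mathbb P(w_{2t}=1)^{1/2t}\to 1$, then $\Gamma$ is amenable.
\item (F\o lner.) Let $\Gamma$ act on $\ell^2(\Gamma)$ by $(gf)(x)=f(g^{-1}x)$. If $\Gamma$ is amenable, then there are finitely supported unit vectors $f$ for which $\sum_{s\in S}\|sf-f\|^2$ is arbitrarily small.
\end{itemize}

Let $\pi$ be an orthogonal representation of a group $\Gamma$ on a real Hilbert space $\cH$. By the Alaoglu--Birkhoff theorem, the projection of a vector onto the space of $\Gamma$-fixed vectors lies in the closed convex hull of its orbit. A {\em cocycle} is a map $b:\Gamma\to\cH$ with $b(gh)=b(g)+\pi(g)b(h)$.

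\begin{lemma}\label{vanish}
Let $b$ be a cocycle, and let $C\leq \Gamma$ have a perfect subgroup of finite index. If $Q$ is the orthogonal projection onto a closed subspace consisting of $C$-fixed vectors, then $Qb(\gamma)=0$ for all $\gamma\in C$.
\end{lemma}

\begin{proof}
We have $Q\pi(\gamma)=Q$ for $\gamma\in C$, so $Qb$ is a homomorphism from $C$ to the torsion-free abelian group $\cH$. It vanishes on the perfect subgroup, which contains a positive power of every element of $C$.
\end{proof}

\subsection{Self-similar groups}

Let $V$ be a finite set, and regard the set $V^*$ of finite words as a rooted tree. If $g$ is an automorphism of this tree and $v\in V^*$, the {\em section} $g|_v$ is defined by $g(vw)=g(v)\,g|_v(w)$. Sections satisfy $(gh)|_v=g|_{h(v)}\,h|_v$. We write $h_v$ for the automorphism that sends $vw$ to $v\,h(w)$ and fixes all words not beginning with $v$.

A group $G$ of tree automorphisms is {\em self-similar} if it contains all sections of its elements. It is {\em contracting} if, in addition, there is a finite set that contains $g|_v$ for each $g\in G$ and all sufficiently long $v$ (depending on $g$). See \cite{N1}.

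\section{Subshifts with subcubic complexity}\label{upper}

Throughout this section $c_X(n)=o(n^3/\log^2 n)$. We show that a product of $t$ random automorphisms usually has range $O(\sqrt{t\log t})$, and that only $e^{o(t)}$ automorphisms have such a range.

\subsection{The range of a random product}

Let $S\subset\Aut(X)$ be a nonempty finite symmetric set whose elements have range at most $r\geq1$. Let $s_1,s_2,\ldots$ be independent uniform elements of $S$, and set $w_t=s_t\cdots s_1$.

\begin{lemma}\label{range}
Let $D=\lceil 16r\sqrt{t\log t}\,\rceil$. The probability that $w_t$ has range at most $D$ tends to $1$ as $t\to\infty$.
\end{lemma}

\begin{proof}
Take $t$ large enough that $2r\leq D\leq rt$, and let $\Aut(X)$ act diagonally on $X\times X$. For $z=(x,y)$, let $\varphi(z)$ be the largest integer $k\in[0,D]$ such that $x_i=y_i$ for all $|i|<k$. Then $\varphi(sz)\geq\varphi(z)-r$ for $s\in S$. Since $S$ is symmetric, $|\varphi(sz)-\varphi(z)|\leq r$. Put
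\[\delta(z)=\frac1{|S|}\sum_{s\in S}\big(\varphi(sz)-\varphi(z)\big).\]
Given $z_0\in X\times X$, let $z_k=s_kz_{k-1}$ and define
\[M(z_0;s_1,\ldots,s_t)=\varphi(z_t)-\varphi(z_0)-\sum_{k=0}^{t-1}\delta(z_k).\]
For fixed $z_0$ this is a sum of $t$ martingale differences, each bounded by $2r$. By Azuma's inequality,
\[\mathbb P\big(|M(z_0;s_1,\ldots,s_t)|\geq D/2\big)\leq 2\exp\Big(-\frac{D^2}{32r^2t}\Big)\leq 2t^{-8}.\]

The function $M(z_0;\,\cdot\,)$ depends only on the coordinates $|i|<D+rt$ of $z_0$. So there are at most $c_X(4rt)^2=O(t^6)$ such functions. The sequence $(s_t^{-1},\ldots,s_1^{-1})$ has the same law as $(s_1,\ldots,s_t)$. Hence, with probability $1-O(t^{-2})$,
\[|M(z;s_1,\ldots,s_t)|<D/2\quad\text{and}\quad |M(z;s_t^{-1},\ldots,s_1^{-1})|<D/2\]
hold simultaneously for all $z\in X\times X$.

Suppose that this happens. For every $z_0$,
\begin{multline*}
M(z_0;s_1,\ldots,s_t)-M(z_t;s_t^{-1},\ldots,s_1^{-1})\\
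=2\big(\varphi(z_t)-\varphi(z_0)\big)-\delta(z_0)+\delta(z_t),
\end{multline*}
and therefore $|\varphi(z_t)-\varphi(z_0)|<D/2+r\leq D$. In particular, $\varphi(z_0)=D$ implies $\varphi(z_t)>0$. That is, if $x_i=y_i$ for $|i|<D$, then $(w_tx)_0=(w_ty)_0$.
\end{proof}

\subsection{Counting automorphisms}

\begin{lemma}\label{count}
The number $N(D)$ of automorphisms of $X$ of range at most $D$ satisfies $\log N(D)=o(D^2/\log D)$.
\end{lemma}

\begin{proof}
Choose $n\in[2D+1,3D]$ such that
\[d:=c_X(n+1)-c_X(n)\leq c_X(3D+1)/D.\]
The Rauzy graph has vertex set $\mathcal L_n(X)$, and each word of $\mathcal L_{n+1}(X)$ is an edge from its prefix to its suffix. At most $2d$ edges leave right-special vertices, and at most $2d$ edges enter left-special vertices. Delete all of these edges. What remains is a disjoint union of directed cycles and directed paths, where a single vertex counts as a path. Every walk in the remaining graph spells a word of $X$, because each of its vertices except possibly the last has a unique right extension.

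We count the components. The last vertex of each path has lost an outgoing edge, so there are at most $4d$ paths. There are at most $c_X(n)/D$ cycles of length at least $D$. Cycles of length $q<D$ correspond to distinct periodic orbits of least period $q$. By the Fine--Wilf theorem, periodic points with least period in $[2^i,2^{i+1})$ are determined by their coordinates in $[0,2^{i+2})$. So the number of these cycles is at most $\sum_{2^i<D}c_X(2^{i+2})/2^i$. In total there are $o(D^2/\log^2 D)$ components.

Now cut each component with $q$ vertices into $\lceil q/D\rceil$ walks with at most $D$ vertices each. The number of walks exceeds the number of components by at most $c_X(n)/D$. We obtain a set of $o(D^2/\log^2D)$ words of $X$, each of length at most $4D$, such that every word of $\mathcal L_{2D+1}(X)$ occurs in one of them. An automorphism of range at most $D$ is determined by the images of these words. There are at most $c_X(4D)=O(D^3)$ choices for each image, and the lemma follows.
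\end{proof}

\subsection{Proof of Theorem \ref{thmupper}}

Let $S$, $w_t$ and $D$ be as in Lemma~\ref{range}. Since $D^2/\log D=O(t)$, Lemma~\ref{count} gives $N(D)=e^{o(t)}$. For large $t$, the product $w_t$ has range at most $D$ with probability at least $1/2$. By symmetry and the Cauchy--Schwarz inequality,
\[\mathbb P(w_{2t}=1)=\sum_g\mathbb P(w_t=g)^2\geq\frac1{4N(D)}=e^{-o(t)}.\]
By Kesten's criterion, $S$ generates an amenable group. Since $S$ was arbitrary, $\Aut(X)$ is amenable. \qed

\section{A nonamenable contracting group}\label{group}

\subsection{The group and its orbits}\label{defG}

Fix an odd integer $m\geq7$ and an integer $K>m$. Let
\[I=\{1,\ldots,m\},\qquad J=\{1,\ldots,K\},\qquad V=J\times I.\]
A {\em label} is an element of $\Lambda=J\times\{1,\ldots,m-1\}$. We call the label $(j,i)$ even or odd according to the parity of $i$. Set $\en(i)=1$ if $i$ is even and $\en(i)=m$ if $i$ is odd, and note that $\en(i)\notin\{i,i+1\}$. For $\lambda=(j,i)$, define an involution $e_\lambda=e_{j,i}$ of the tree $V^*$ recursively by
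\[
e_\lambda\big((j',x)w\big)=
\begin{cases}
(j',x)\,e_\lambda(w)&\text{if } x=\en(i),\\
(j,i+1)\,w&\text{if }(j',x)=(j,i),\\
(j,i)\,w&\text{if }(j',x)=(j,i+1),\\
(j',x)\,w&\text{otherwise.}
\end{cases}
\]
In words, $e_\lambda$ finds the first letter whose $I$-coordinate is not $\en(i)$, and applies to it the transposition of $(j,i)$ and $(j,i+1)$. Let
\[G=G(m,K)=\langle e_\lambda:\lambda\in\Lambda\rangle.\]
Every section of $e_\lambda$ is $e_\lambda$ or $1$, so $G$ is self-similar.

Generators with distinct labels of the same parity have disjoint supports. So the even and the odd generators generate finite abelian groups $A_0$ and $A_1$ respectively. We use the generating set $S=A_0\cup A_1$, and write $|g|$ for word length with respect to $S$.

For $\beta\in J^n$, let $V_\beta\subset V^n$ be the set of the $m^n$ words whose $J$-coordinates spell $\beta$. Each $V_\beta$ is $G$-invariant. Define words $W_\beta$ of length $m^n-1$ over $\Lambda$ as follows. The word $W_\varnothing$ is empty, and
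\begin{equation}\label{W}
W_{\beta j}=W_\beta\,(j,1)\,\overline{W_\beta}\,(j,2)\,W_\beta\,(j,3)\cdots\overline{W_\beta}\,(j,m-1)\,W_\beta,
\end{equation}
where the bar denotes reversal. The next lemma says that $G$ acts on $V_\beta$ as on a path whose edges are labeled by $W_\beta$.

\begin{lemma}\label{path}
Let $\beta\in J^n$, $M=m^n$ and $W_\beta=\lambda_1\cdots\lambda_{M-1}$. The set $V_\beta$ can be enumerated as $v_1,\ldots,v_M$ so that:
\begin{enumerate}
\item $\lambda_p$ has the same parity as $p$;
\item $e_\lambda$ exchanges $v_p$ and $v_{p+1}$ whenever $\lambda_p=\lambda$, and fixes all other elements of $V_\beta$;
\item $e_\lambda|_{v_1}=e_\lambda$ for even $\lambda$, and $e_\lambda|_{v_M}=e_\lambda$ for odd $\lambda$. All other sections of generators at elements of $V_\beta$ are trivial.
\end{enumerate}
\end{lemma}

\begin{proof}
This is clear for $n=0$. Assume it for $\beta$, and enumerate $V_{\beta j}$ as
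\[v_1(j,1),\ldots,v_M(j,1),\ \ v_M(j,2),\ldots,v_1(j,2),\ \ v_1(j,3),\ \ldots,\ v_M(j,m).\]
Statement (1) follows from (\ref{W}) because $M$ is odd. By (1) and (2) for $\beta$, even generators fix $v_1$ and odd generators fix $v_M$.

If $e_\lambda|_{v_p}$ is trivial, then $e_\lambda$ sends $v_p(j,x)$ to $e_\lambda(v_p)(j,x)$. These moves account for the copies of $W_\beta$ and $\overline{W_\beta}$ in (\ref{W}). The only other moves are made by $e_{j,i}$. It exchanges $v_M(j,i)$ with $v_M(j,i+1)$ if $i$ is odd, and $v_1(j,i)$ with $v_1(j,i+1)$ if $i$ is even. These account for the separating labels in (\ref{W}), which proves (2).

Finally, the only nontrivial sections of generators on $V_{\beta j}$ are at $v_1(j,1)$ for even labels and at $v_M(j,m)$ for odd labels. This is (3).
\end{proof}

In particular, $G$ is transitive on each $V_\beta$, so $G$ is infinite. Each $s\in S$ moves every vertex by at most one step along the path. An element $s\in A_0$ fixes $v_1$, has section $s$ there, and has trivial sections on the rest of $V_\beta$. The same holds for $A_1$ and $v_M$.

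If $g=s_k\cdots s_1$ is a word in $S$, the {\em trajectory} of a vertex $v$ under this word is the sequence $u_i=s_i\cdots s_1(v)$, $1\leq i\leq k$.

\begin{lemma}\label{words}
Let $n\geq1$, $\beta\in J^n$, and let $v_1\in V_\beta$ be as in Lemma~\ref{path}.
\begin{enumerate}
\item For all $g\in G$ and $v\in V^n$ we have $\big|g|_v\big|\leq 1+|g|/(m^n-1)$. In particular, $G$ is contracting.
\item For each $g\in G$ there is a word in $S$ that fixes $v_1$, has section $g$ at $v_1$, and under which the trajectory of $v_1$ visits each vertex at most $2|g|$ times.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Write $g=s_k\cdots s_1$ with $k=|g|$, and let $u_0=v$. Then $g|_v$ is the product of the sections $s_i|_{u_{i-1}}$. A nontrivial factor either lies in $A_0$ and arises at the first vertex of the path, or lies in $A_1$ and arises at the last vertex. Passing from one end to the other takes at least $m^n-1$ steps. So the factors can be grouped into at most $1+k/(m^n-1)$ elements of $S$. For large $n$ this gives $g|_v\in S$.

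(2) Such words can be concatenated, so it suffices to treat $g=s\in S$. If $s\in A_0$, use the word $s$. If $s\in A_1$, let $q=e_{\lambda_{M-1}}\cdots e_{\lambda_1}$. This word moves $v_1$ along the path to $v_M$. Since $\lambda_1$ is odd, Lemma~\ref{path}(3) gives $q|_{v_1}=1$. The word $q^{-1}sq$ has the required properties.
\end{proof}

By (2) and transitivity on $V_\beta$, for every $v\in V^*$ each element of $G$ is the section at $v$ of some element of $G$ fixing $v$.

\subsection{Commuting copies of the commutator subgroup}

Let $H=[G,G]$. Since $G$ is generated by finitely many involutions, $H$ has finite index.

\begin{lemma}\label{branch}
The group $H$ is perfect, and $h_v\in H$ for all $h\in H$ and $v\in V^*$.
\end{lemma}

\begin{proof}
For a permutation $\tau$ of $I$ and $j\in J$, let $[\tau]_j$ be the tree automorphism that sends $(j,x)w$ to $(j,\tau x)w$ and fixes all other words. Then
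\[e_{j,i}=[(i\ \ i{+}1)]_j\;d_{j,i},\]
where $d_{j,i}$ acts as $e_{j,i}$ below each letter $(j',\en(i))$, $j'\in J$, and trivially elsewhere.

Let $2\leq i\leq m-3$. The involutions $d_{j,i}$ and $d_{j,i+1}$ commute with each other and with the transpositions appearing in $e_{j,i}$ and $e_{j,i+1}$. Hence $(e_{j,i}e_{j,i+1})^2=[\tau]_j$ for a $3$-cycle $\tau$ on $\{i,i+1,i+2\}$. These $3$-cycles generate the alternating group on $\{2,\ldots,m-1\}$. Conjugating $[(2\ 3\ 4)]_j$ by $e_{j,1}$ gives $[(1\ 3\ 4)]_j$. Conjugating $[(m{-}3\ \ m{-}2\ \ m{-}1)]_j$ by $e_{j,m-1}$ gives $[(m{-}3\ \ m{-}2\ \ m)]_j$. So $G$ contains the perfect group
\[R=\prod_{j\in J}[\Alt(I)]_j .\]

A conjugate of $e_{j,i}$ by an element of $R$ has the following form. It acts as $e_{j,i}$ below one letter $(j',x_{j'})$ for each $j'\in J$, it exchanges two letters $(j,y)$ and $(j,z)$, and it is trivial elsewhere. Since $\Alt(I)$ is $3$-transitive, the $x_{j'}$, $y$ and $z$ can be prescribed freely, provided that $x_j,y,z$ are distinct. Such a conjugate involves at most three letters from each set $\{j'\}\times I$. As $m\geq7$, for any labels $\lambda,\lambda'$ we can choose $R$-conjugates $\tilde e$ of $e_\lambda$ and $\tilde e'$ of $e_{\lambda'}$ in either of two ways.

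\medskip
{\bf (i)} They involve no common letter. Then they commute.

{\bf (ii)} Their only common letter is a prescribed $v\in V$, below which they act as $e_\lambda$ and $e_{\lambda'}$. Then $[\tilde e,\tilde e']=([e_\lambda,e_{\lambda'}])_v$.
\medskip

By (i), the quotient of $G$ by the normal closure of $R$ is abelian. Since $R$ is perfect, this normal closure equals $H$. So $H$ is generated by perfect subgroups, and is perfect.

By (ii), for $v\in V$ the subgroup $\{g\in G:g_v\in G\}$ contains all commutators of generators. It is normal in $G$, because every element of $G$ is the section at $v$ of an element fixing $v$. So it contains $H$. The group $\{h_v:h\in H\}$ is therefore a perfect subgroup of $G$, and hence lies in $H$. The statement for longer words follows by induction, since $h_{vw}=(h_w)_v$.
\end{proof}

Fix $n\geq1$. For $u\in V^n$ define
\[H_u=\{h_u:h\in H\},\qquad C_u=\{g\in G: g(u)=u,\ g|_u=1\},\]
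and let $L=\prod_{u\in V^n}H_u$. By Lemma~\ref{branch}, $L$ is the subgroup of $G$ consisting of the elements that fix $V^n$ pointwise and whose sections at $V^n$ all lie in $H$. So $L$ is perfect, normal and of finite index in $G$. We will also use the following facts.
\begin{itemize}
\item $C_u$ commutes with $H_u$, and $gC_ug^{-1}=C_{g(u)}$ for $g\in G$.
\item $C_u\cap L=\prod_{u'\neq u}H_{u'}$ is a perfect subgroup of finite index in $C_u$.
\end{itemize}

\subsection{Cocycles are small on one of the copies}

The next proposition is where $K>m$ becomes useful. The energy of a cocycle is shared among the $K^n$ paths $V_\beta$, whereas crossing one path costs only a factor of $m^n$.

\begin{proposition}\label{cocycle}
Let $T\subset H$ be finite, and let $\ell\geq1$ satisfy $|t|\leq\ell$ for all $t\in T$. Let $b$ be a cocycle for an orthogonal representation $\pi$ of $G$ on $\cH$, with $\sum_{s\in S}\|b(s)\|^2\leq1$. For every $n\geq 1$ there are $v\in V^n$ and a finitely supported probability measure $\theta$ on $C_v$ such that
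\[\Big\|\sum_{\gamma}\theta(\gamma)\pi(\gamma)b(t_v)\Big\|<3\ell\,(m/K)^{n/2}\qquad\text{for all }t\in T.\]
\end{proposition}

\begin{proof}
Let $\cH_0$ be the space of $L$-fixed vectors and let $\cH_1=\cH_0^\perp$. Both are $G$-invariant, since $L$ is normal. By Lemma~\ref{vanish}, $b(L)\subset\cH_1$. For $u\in V^n$, let $Q_u$ be the orthogonal projection onto the space of $C_u$-fixed vectors in $\cH_1$. Then
\begin{equation}\label{equiv}
\pi(g)Q_u=Q_{g(u)}\pi(g)\qquad(g\in G).
\end{equation}

\medskip
{\bf Step 1: the $Q_u$ have mutually orthogonal ranges.} Let $\xi$ be in the range of $Q_u$, and let $P$ be the projection onto the $H_u$-fixed vectors. Since $C_u$ commutes with $H_u$, the vector $P\xi$ is fixed by both groups, so it lies in $\cH_0$. Thus $\|P\xi\|^2=\langle\xi,P\xi\rangle=0$. So $\xi$ is orthogonal to all $H_u$-fixed vectors. For $u'\neq u$ these include the range of $Q_{u'}$, because $H_u\subset C_{u'}$.

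\medskip
{\bf Step 2: choice of $v$.} Put $a(u)=\big(\sum_{s\in S}\|Q_ub(s)\|^2\big)^{1/2}$. By Step 1, $\sum_{u\in V^n}a(u)^2\leq1$. So some $\beta\in J^n$ satisfies $\sum_{u\in V_\beta}a(u)^2\leq K^{-n}$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{CS}
\sum_{u\in V_\beta}a(u)\leq (m/K)^{n/2}.
\end{equation}
Let $v=v_1$ be the first vertex of $V_\beta$.

\medskip
{\bf Step 3: a bound on $Q_vb(t_v)$.} Let $t\in T$. By Lemma~\ref{words}(2), there is a word $g=s_k\cdots s_1$ with $g(v)=v$ and $g|_v=t$ whose trajectory $u_i=s_i\cdots s_1(v)$ visits each element of $V_\beta$ at most $2\ell$ times. We have
\[b(g)=\sum_{i=1}^k\pi(s_k\cdots s_{i+1})b(s_i)\quad\text{and}\quad s_k\cdots s_{i+1}(u_i)=v.\]
So (\ref{equiv}) and (\ref{CS}) give
\[\|Q_vb(g)\|\leq\sum_{i=1}^k\|Q_{u_i}b(s_i)\|\leq\sum_{i=1}^ka(u_i)\leq2\ell\,(m/K)^{n/2}.\]
Now $g=\gamma t_v$ for some $\gamma\in C_v$, and $Q_vb(\gamma)=0$ by Lemma~\ref{vanish}. Hence
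\[Q_vb(g)=Q_vb(\gamma)+Q_v\pi(\gamma)b(t_v)=Q_vb(t_v),\]
and so $\|Q_vb(t_v)\|\leq2\ell\,(m/K)^{n/2}$.

\medskip
{\bf Step 4: averaging.} Apply the Alaoglu--Birkhoff theorem to the diagonal action of $C_v$ on $\cH_1^{\,T}$ and the vector $(b(t_v))_{t\in T}$. It shows that $(Q_vb(t_v))_{t\in T}$ is a limit of finite convex combinations of the $C_v$-translates of this vector. A sufficiently close combination defines $\theta$.
\end{proof}

\subsection{Proof of Theorem \ref{thmgroup}}

By Lemma~\ref{words}, it remains to prove that $G$ is not amenable. For a nonzero finitely supported $f:G\to\mathbb R$, let
\[\mathcal E(f)=\frac{1}{\|f\|^2}\sum_{s\in S}\|sf-f\|^2 .\]
For $\rho\in\n$, let $E_\rho$ be the minimum of $\mathcal E(f)$ over all $f$ supported in the ball $\{g:|g|\leq\rho\}$. Let $f_\rho$ be a unit vector that attains it. Since $G$ is infinite, $E_\rho>0$. Suppose that $G$ is amenable, so that $E_\rho\to0$. We will find, for some $\rho$, a function supported in the same ball that does better than $f_\rho$.

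\medskip
{\bf Constants.} Choose a finite set $Z$ with $G=\bigsqcup_{z\in Z}zH$. For $s\in S$ and $z\in Z$, write $sz=z't_{s,z}$ with $z'\in Z$ and $t_{s,z}\in H$. Let $T$ be the set of all $t_{s,z}$, and let $\ell\geq1$ bound the lengths of the elements of $T\cup Z$. Since $K>m$, we can fix $n\geq1$ such that $\eta=3\ell\,(m/K)^{n/2}$ satisfies
\begin{equation}\label{eta}
4\,|S|\,|T|\,\eta^2<1.
\end{equation}

\medskip
{\bf A limiting cocycle.} Fix a nonprincipal ultrafilter $\mathcal U$ on $\n$. Let $\cH$ be the corresponding Hilbert space ultrapower of $\ell^2(G)$, and let $\pi$ be the representation on $\cH$ given by left translation. Since $\|gf_\rho-f_\rho\|\leq|g|\sqrt{E_\rho}$, the sequence
\[b(g)=\Big(\frac{gf_\rho-f_\rho}{\sqrt{E_\rho}}\Big)_{\rho\in\n}\]
defines an element of $\cH$. The map $b$ is a cocycle with $\sum_{s\in S}\|b(s)\|^2=1$. Let $v\in V^n$ and $\theta$ be given by Proposition~\ref{cocycle}, and let $\rho_0$ bound the lengths of the elements in the support of $\theta$. Note that $v$, $\theta$ and $\rho_0$ do not depend on $\rho$.

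Define $F_\rho=\sum_\gamma\theta(\gamma)\,\gamma f_\rho$. This function is supported in the ball of radius $\rho+\rho_0$, and $\|F_\rho-f_\rho\|\leq\rho_0\sqrt{E_\rho}\to0$. Since $t_v$ commutes with $C_v$,
\[t_vF_\rho-F_\rho=\sum_\gamma\theta(\gamma)\,\gamma\,(t_vf_\rho-f_\rho).\]
So for all $\rho$ in some set belonging to $\mathcal U$, we have $\|F_\rho\|\geq1/2$ and $\|t_vF_\rho-F_\rho\|\leq\eta\sqrt{E_\rho}$ for every $t\in T$. Fix such a $\rho$, large enough that
\begin{equation}\label{rho}
\ell+1+(\rho+\rho_0)/3\leq\rho .
\end{equation}
Then
\begin{equation}\label{small}
\sum_{t\in T}\|t_vF_\rho-F_\rho\|^2\leq4\,|T|\,\eta^2E_\rho\,\|F_\rho\|^2.
\end{equation}

\medskip
{\bf Restriction to a coset.} Left multiplication by $H_v$ preserves each coset $H_vy$, so both sides of (\ref{small}) are sums over these cosets. The inequality therefore holds on some coset where $F_\rho$ does not vanish identically. Choose $y$ in this coset with $F_\rho(y)\neq0$, and define $\phi:H\to\mathbb R$ by $\phi(h)=F_\rho(h_vy)$. Then
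\[\sum_{t\in T}\|t\phi-\phi\|^2\leq4\,|T|\,\eta^2E_\rho\,\|\phi\|^2 .\]
If $\phi(h)\neq0$, then $|h_v|\leq2(\rho+\rho_0)$. The element $h$ is the section of $h_v$ at $v$, and $m^n-1\geq6$. So Lemma~\ref{words}(1) gives $|h|\leq1+(\rho+\rho_0)/3$.

\medskip
{\bf Return to $G$.} Define $\Phi:G\to\mathbb R$ by $\Phi(zh)=\phi(h)$ for $z\in Z$ and $h\in H$. By (\ref{rho}), $\Phi$ is supported in the ball of radius $\rho$. If $sz=z't_{s,z}$, then $(s\Phi)(z'h)=(t_{s,z}\phi)(h)$ for all $h\in H$. Hence
\[\|s\Phi-\Phi\|^2=\sum_{z\in Z}\|t_{s,z}\phi-\phi\|^2\leq|Z|\sum_{t\in T}\|t\phi-\phi\|^2,\]
while $\|\Phi\|^2=|Z|\,\|\phi\|^2$. By (\ref{eta}),
\[\mathcal E(\Phi)\leq4\,|S|\,|T|\,\eta^2E_\rho<E_\rho .\]
This contradicts the definition of $E_\rho$. \qed

\section{Sharpness of the exponent}\label{sharp}

We keep the notation of Section~\ref{group}, and set $\alpha=\log K/\log m>1$. Taking $K=m+1$ with $m$ large makes $\alpha$ as close to $1$ as we wish. So Theorem~\ref{thmlower} follows from Theorem~\ref{thmgroup} and the next proposition.

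\begin{proposition}\label{realize}
There is a subshift $X$, the orbit closure of a recurrent point, such that $c_X(n)=O(n^{2+\alpha})$ and $G$ embeds in $\Aut(X)$.
\end{proposition}

\subsection{The subshift}

Each symbol of our alphabet consists of an element of $\Lambda\cup\{0\}$, called its label, and a bit recording whether the symbol is {\em marked}. We write $0$ for the unmarked symbol with label $0$.

A {\em block of level $k\geq1$} is a word of length $m^k$ that has exactly one marked symbol and whose labels spell $W_\beta0$ for some $\beta\in J^k$. Let $\mathcal B_k$ be the set of these blocks. We identify the block with labels $W_\beta0$ and a mark in position $p$ with the vertex $v_p\in V_\beta$. This identifies $\mathcal B_k$ with $V^k$, so $G$ acts on $\mathcal B_k$. It then acts on concatenations of blocks and $0$s, by acting on each block separately.

On such concatenations, Lemma~\ref{path} shows that $e_\lambda$ acts by a local rule:
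\begin{equation}\label{rule}
\text{if position $p$ has label $\lambda$, exchange the bits at $p$ and $p+1$.}
\end{equation}
No two adjacent positions carry the same label $\lambda\in\Lambda$, so this rule is an involution of range $1$.

We now define finite $G$-invariant sets $\mathcal W_k$ of such concatenations. Let $\mathcal W_1=\mathcal B_1$. Given $\mathcal W_k$, let $u_1,\ldots,u_{q_k}$ be a list in which every element of $\mathcal W_k\cup\mathcal B_{k+1}$ appears twice. Put
\[z_{k+1}=0^{N_k}u_10^{N_k}u_2\cdots0^{N_k}u_{q_k}0^{N_k},\qquad\mathcal W_{k+1}=G\cdot z_{k+1}.\]
The size of $\mathcal W_{k+1}$ does not depend on $N_k$. We can therefore choose $N_k$ so that
\begin{equation}\label{Nk}
N_k>N_{k-1},\qquad N_k\geq\max_i|u_i|,\qquad N_k\geq q_k\,|\mathcal W_{k+1}|,
\end{equation}
where $N_0=0$.

Each $z_k$ occurs twice in $z_{k+1}$, away from its ends. Nesting these occurrences defines a bi-infinite sequence $x$, whose words are exactly the subwords of the $z_k$. The point $x$ is recurrent, and we let $X$ be its orbit closure.

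\subsection{Proof of Proposition \ref{realize}}

The word $e_\lambda z_k$ lies in $\mathcal W_k$, so it occurs in $z_{k+1}$. Hence the rule (\ref{rule}) maps $X$ into $X$ and defines an automorphism $\psi_\lambda$. A product of the $\psi_\lambda$ is the identity on $X$ if and only if it fixes $x$. Since $x$ is a concatenation of blocks and $0$s in which every block appears, this happens if and only if the corresponding product of the $e_\lambda$ fixes every vertex of $V^*$. So the $\psi_\lambda$ generate a copy of $G$.

To estimate the complexity, let $N_k\leq n<N_{k+1}$ with $k\geq1$. For $l>k+1$, a word of $\mathcal W_l$ consists of elements of $\mathcal W_{l-1}\cup\mathcal B_l$ separated by more than $n$ zeros. By induction on $l$, every word of $\mathcal L_n(X)$ occurs in $0^nu0^n$, where either $u\in\mathcal W_{k+1}$ or $u$ is a block.

\medskip
{\bf Case (i): $u\in\mathcal W_{k+1}$.} By (\ref{Nk}), $|u|\leq(2q_k+1)N_k\leq3q_kn$. The number of words that arise is at most
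\[|\mathcal W_{k+1}|\,(3q_kn+n+1)\leq5n\,q_k|\mathcal W_{k+1}|\leq5n^2.\]

{\bf Case (ii): $u$ is a block,} with labels $W_\beta0$. We first count the possible sequences of labels. Choose $d$ with $m^{d-1}<n\leq m^d$. Blocks of level less than $d$ give at most
\[\sum_{i<d}K^i(m^i+n+1)=O(K^dm^d)\]
sequences. If $|\beta|\geq d$, let $\beta'$ be the prefix of $\beta$ of length $d$. By (\ref{W}), $W_\beta$ consists of copies of $W_{\beta'}$ and $\overline{W_{\beta'}}$ separated by single labels. So the sequence of labels occurs in a word $UaU'$ with
\[U,U'\in\{W_{\beta'},\overline{W_{\beta'}},0^{m^d-1}\},\qquad a\in\Lambda\cup\{0\}.\]
There are $O(K^d)$ such words, each of length less than $2m^d$. In all we get $O(K^dm^d)=O(n^{1+\alpha})$ sequences of labels. At most one symbol is marked, so Case (ii) contributes $O(n^{2+\alpha})$ words.

\medskip
Adding the two cases gives $c_X(n)=O(n^{2+\alpha})$. \qed

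\subsection{Proof of Corollary \ref{corfull}}

Let $Y$ and $y$ be obtained from $X$ and $x$ by erasing the marks. The count above gives $c_Y(n)\leq5n^2+O(n^{1+\alpha})=O(n^{1+\alpha})$. The point $y$ is recurrent, is not periodic, and has dense orbit in $Y$. So $Y$ has no isolated points. For $\lambda\in\Lambda$ and $\omega\in Y$, let
\[g_\lambda(\omega)=\begin{cases}\sigma\omega&\text{if }\omega_0=\lambda,\\ \sigma^{-1}\omega&\text{if }\omega_{-1}=\lambda,\\ \omega&\text{otherwise.}\end{cases}\]
This is an involution in the topological full group of $Y$. Identify the orbit of $y$ with $\z$. By Lemma~\ref{path}, $g_\lambda$ permutes the positions of each block with labels $W_\beta0$ as $e_\lambda$ permutes $V_\beta$, and it fixes all positions outside the blocks. Every $\beta$ occurs and the orbit is dense, so the $g_\lambda$ generate a copy of $G$. Theorem~\ref{thmgroup} completes the proof. \qed

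\begin{remark}\rm
For $\beta\in J^{\n}$, the unmarked sequences whose words all occur in the words $W_{\beta_1\cdots\beta_k}$, $k\geq1$, form a subsystem $Y_\beta$ of $X$. It is minimal by (\ref{W}). Labels with first coordinate $j$ have frequency $(m-1)\sum_{k:\beta_k=j}m^{-k}$ in $Y_\beta$, so these subsystems are pairwise distinct. If we keep a single $\beta$ and allow at most one mark, we obtain a $G$-invariant subsystem of $X$ of complexity $O(n^2)$. By Theorem~\ref{thmupper}, $G$ acts on it through an amenable quotient. Thus the nonamenability of $\Aut(X)$ is produced by the number of these subsystems, and not by any one of them.
\end{remark}

\end{document}
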